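# The geometric limit of the canonical lift complement of a random geodesic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A filling closed geodesic on a closed hyperbolic surface lifts to a hyperbolic knot in the unit tangent bundle. We prove that, for generic long geodesics, the knot complements converge in the sense of Benjamini and Schramm. The limit is the same for all surfaces, it is not $\mathbb H^3$, and it can be built from random permutations. We bound the volume from above by drilling and from below by bounded cocycles, and we show that the two bounds match. Natural maps then turn the matching volumes into matching geometry.

## 1. Introduction

### 1.1. Volumes of lift complements

Let $X$ be a closed oriented hyperbolic surface. An oriented closed geodesic $\gamma$ lifts to a periodic orbit of the geodesic flow on $\mathrm{UT}(X)$, which we also call $\gamma$. Set $M_\gamma=\mathrm{UT}(X)\setminus\gamma$. When $\gamma$ is primitive and filling, $M_\gamma$ is hyperbolic of finite volume [FH]. The basic problem is to understand this hyperbolic structure in terms of $\gamma$.

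### 1.2. Bounds in terms of length

Most work has concerned the volume. Bergeron, Pinsky and Silberman [BPS] proved $\mathrm{Vol}(M_\gamma)\le C_X\,\ell(\gamma)$. Combinatorial lower bounds are given in [RM] and, for the modular surface, in [HIR]. There is no lower bound by length for all curves, since some sequences of geodesics have bounded volume. For arithmetic families, the computations of [BrPS] show linear growth.

Generic geodesics were studied by Cremaschi, Krifka, Martínez-Granado and Vargas Pallete [CKMV]. They work in the projective tangent bundle of a surface glued without twists from isometric pants. They obtain the lower bound $\ell(\gamma)^{\beta}$ for every $\beta<\delta/2$, where $\delta<1$ is the dimension of the limit set of the pants.

These results do not say what $M_\gamma$ looks like near a typical point. That is the question we answer.

### 1.3. Statement of the theorem

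A uniformly random frame in a finite-volume hyperbolic 3-manifold $M$ identifies $\pi_1M$ with a random subgroup of $\mathrm{PSL}_2\mathbb C$. Let $\mu_M$ be its law on the compact Chabauty space of closed subgroups. Weak convergence of these laws is *Benjamini–Schramm convergence* [ABB+]. It means that, for each $r$, the ball of radius $r$ about a random point converges in distribution.

The model for the limit is as follows. Draw a permutation $\pi\in S_k$ as $k$ punctures in a square. Take the product of the punctured square with an interval. At the bottom, pinch the curves around the $i$ lowest punctures, and at the top, pinch the curves around the $i$ leftmost ones. For most $\pi$ this gives a maximal cusp, with convex core $N(\pi)$ of volume $V(\pi)$. Let $\mu_k$ be the law of the Kleinian group seen from a uniformly random frame in $\bigsqcup_{\pi\in S_k}N(\pi)$.

A set of closed geodesics has *density one* if its proportion among those of length at most $L$ tends to $1$.

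**Theorem A.** *The limits*
$$\mu_\infty=\lim_{k\to\infty}\mu_k,\qquad \kappa=\lim_{k\to\infty}\frac{\mathbb E\,V(\pi)}{k\log k}\in(0,\infty)$$
*exist, where $\pi$ is uniform in $S_k$. For every closed hyperbolic surface $X$ there is a set of closed geodesics of density one along which*
$$\mu_{M_\gamma}\longrightarrow\mu_\infty\qquad\text{and}\qquad \mathrm{Vol}(M_\gamma)\sim\kappa\,\ell(\gamma).$$
*The measure $\mu_\infty$ is not the point mass at the trivial group.*

Thus every bounded continuous local statistic of $M_\gamma$ has a limit that does not depend on $X$. Applying this to the injectivity radius gives the following.

**Corollary B.** *For all but countably many $r>0$, the volume of the $r$-thin part of $M_\gamma$, divided by $\ell(\gamma)$, converges along this set to a constant independent of $X$. The constant is positive for large $r$.*

Petri and Raimbault [PR] found a nontrivial limit for a different model of random 3-manifolds, built from explicit polyhedra. No geometric decomposition of $M_\gamma$ is available in advance, and we know of no earlier limit theorem for its local geometry. We treat only closed surfaces and the unit tangent bundle, and we do not evaluate $\kappa$.

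### 1.4. Short outline

Section 2 collects background and Section 3 sketches the proof. Section 4 shows that a random geodesic is locally Poisson. The method is that of [DFL]; see [ALSW] for a related Poisson limit on the surface.

Section 5 builds a drilled model of $M_\gamma$ using a construction of Agol [Ag]. Section 6 proves the matching lower bound and is the main step. It adapts the idea of summing projected cocycles, used for graphs of groups in [BBF+], to a setting with no tree.

Section 7 proves Theorem A. Appendix A contains a stability statement for natural maps, following [BCG] and [BBCG].

## 2. Background

### 2.1. Notation

We choose $\gamma$ uniformly among the primitive closed geodesics with length in $[L,L+1]$. A property holds *typically* if its probability tends to $1$ as $L\to\infty$. The letter $C$ denotes a constant that may change from line to line. The regular ideal tetrahedron and octahedron have volumes $v_3$ and $v_8$.

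### 2.2. Dynamics

Let $\mathcal O$ be the space of flow lines in the universal cover of $\mathrm{UT}(X)$. It is a plane. The weak stable and unstable foliations descend to its *vertical* and *horizontal* foliations. The lifts of $\gamma$ form a discrete set of *punctures* in $\mathcal O$, no two on the same leaf.

A unit vector $g\in\mathrm{PSL}_2\mathbb R$ gives a chart in which $(x,y)$ is the geodesic from $g(y)$ to $g(1/x)$. Leaves are coordinate lines. Flowing $g$ for time $t$ changes the coordinates to $(e^tx,e^{-t}y)$. Liouville measure is $(1-xy)^{-2}dx\,dy\,dt$; let $\mathcal V$ be its total mass on $\mathrm{UT}(X)$.

We rescale every chart by $\varrho^{-1}$, where $\varrho=(\mathcal V/L)^{1/2}$. Let $\Pi_g$ be the set of punctures in the rescaled chart at $g$. Its mean density is asymptotically $1$.

We use exponential multiple mixing [BEG] of the geodesic flow $g_t$. For each $r$ there are $d,c,C>0$ such that, for the Liouville probability measure,
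$$\Big|\int\prod_{i=1}^r u_i\circ g_{t_i}-\prod_{i=1}^r\int u_i\Big|\le Ce^{-c\min_{i\ne j}|t_i-t_j|}\prod_{i=1}^r\|u_i\|_{C^d}.$$

### 2.3. Topology

Consider $k$ punctures in a rectangle, with distinct coordinates. Their *pattern* is the permutation comparing the two coordinate orders.

An *$x$-bracketing* is a pants decomposition whose curves surround intervals of the $x$-order. The *$x$-comb* is the bracketing by the curves around the $i$ leftmost punctures, $2\le i<k$. The $y$-versions are defined in the same way.

A pattern is *indecomposable* if its two combs have no common curve. This fails for a proportion $O(1/k)$ of $S_k$.

For indecomposable $\pi$ there is a unique hyperbolic structure $\hat N$ on the punctured rectangle times $\mathbb R$ in which the punctures, the outer boundary, the $y$-comb at the bottom and the $x$-comb at the top are parabolic [KMS]. Its convex core $N(\pi)$ is bounded by totally geodesic thrice-punctured spheres of total area less than $4\pi k$. For decomposable $\pi$ we set $N(\pi)=\emptyset$ and $V(\pi)=0$.

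A *move* is an elementary move between pants decompositions. A *comb step* replaces the $y$-comb of an indecomposable pattern by its $x$-comb.

**Lemma 2.1.** *Let $\varphi$ be pseudo-Anosov, and suppose $\varphi(\mathcal Q)$ is joined to the pants decomposition $\mathcal Q$ by moves and comb steps. Then the mapping torus of $\varphi$ is a Dehn filling of a hyperbolic manifold made of one piece per step, glued along geodesic pants. A move contributes volume at most $2v_8$, and a comb step contributes $N(\pi)$.*

For moves this is [Ag, Lemma 2.3]. One drills each curve when it appears and glues the pieces along their rigid boundary pants. The proof applies unchanged to the pieces $N(\pi)$. No curve survives forever, because $\varphi$ has no periodic curve.

**Lemma 2.2.** *Consider $n$ punctures in a rectangle.*

1. *Two $x$-bracketings differ by at most $2n$ moves.*
2. *Cut the rectangle into $q$ horizontal strips, and suppose each strip is surrounded by a curve and carries its $x$-comb. Then $Cn\log(2q)$ moves lead to the $x$-comb of the whole rectangle.*

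*Proof.* Bracketings are binary trees and rotations are moves. At most $n$ rotations turn any tree into the comb. This proves (1).

For (2), merge the strips in pairs; it suffices to treat $q=2$. By (1), give each strip the comb that starts from the right. Now transfer the punctures, in order from the left, to a growing comb. Each transfer takes place in a sphere with five holes: the growing comb, the moving puncture, the two remainders, and the outside. It is one of two fixed changes, so it takes boundedly many moves. ∎

**Lemma 2.3.** *The ratios $V(\pi)/k$, for $\pi\in S_k$ and $k\geq 3$, are unbounded.*

*Proof.* Let $\varphi=\begin{pmatrix}2&1\\1&1\end{pmatrix}$ act on the torus punctured at its $p$-torsion points. The mapping torus of $\varphi^r$ covers the figure-eight knot complement and has volume $2v_3rp^2$.

Take a Markov partition and put the $x$-comb in each rectangle. Rebracket along the vertical strips that $\varphi^r$ maps to horizontal strips, and apply $\varphi^r$. After $C_r$ moves outside the strips, each rectangle is as in Lemma 2.2(2).

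Slide the punctures vertically within each strip so that their heights increase with $x$. The decomposition is then a $y$-bracketing. Rebracket to the $y$-comb, and pass to the $x$-comb by one comb step between each two consecutive common curves. These steps have patterns $\pi_i$ of total size at most $2p^2$. Dehn filling decreases volume, so
$$2v_3rp^2\le\sum_iV(\pi_i)+Cp^2+C_r .$$
Take $r$ large and then $p$ large. ∎

### 2.4. Geometry

Let $M$ be a cusped hyperbolic 3-manifold, and let $\mathcal C$ be the set of cusps of its universal cover. A bounded alternating $\pi_1M$-invariant cocycle $\Omega$ on $\mathcal C^4$ can be evaluated on the fundamental class. The Gromov–Thurston theorem [Th, Fra] gives
$$|\Omega[M]|\le\|\Omega\|_\infty\,\mathrm{Vol}(M)/v_3. \tag{2.1}$$

Fix a metric $d$ for weak convergence of probability measures on the Chabauty space. The following is proved in Appendix A.

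**Proposition 2.4.** *For every $\eta>0$ there is $\varepsilon>0$ with the following property. If the hyperbolic manifold $M$ is a Dehn filling of the finite-volume hyperbolic manifold $M'$ and $\mathrm{Vol}(M)\ge(1-\varepsilon)\mathrm{Vol}(M')$, then $d(\mu_M,\mu_{M'})\le\eta$.*

## 3. Outline of the Main Theorem

Put $\alpha_k=\mathbb EV(\pi)/(k\log k)$.

1. At scale $L^{-1/2}$ the punctures form a Poisson process. So the patterns they form in rectangles are uniformly random.
2. By drilling $M_\gamma$ we obtain a manifold $M'$ of volume about $\alpha_kL$, consisting mostly of equidistributed copies of the cores $N(\pi)$. Hence $\mu_{M'}$ is close to $\mu_k$.
3. Each rectangle containing a pattern $\pi$ gives a cocycle on $M_\gamma$, of norm at most $v_3$ and value about $V(\pi)$. We average these cocycles over all positions and shapes of the rectangle. A given quadruple of cusps is seen by essentially one rectangle of each shape, and only in a range of shapes of logarithmic length $\log k+O(1)$. This shows that $\mathrm{Vol}(M_\gamma)$ is at least about $\alpha_kL$.
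4. The filling $M'\to M_\gamma$ therefore nearly preserves volume, so $\mu_{M_\gamma}$ is close to $\mu_k$. Since $\mu_k$ depends on neither $\gamma$ nor $X$, both sequences converge, to the same limit.

## 4. Random geodesics are locally Poisson

Let $\Pi$ be a Poisson process of intensity $1$ in the plane.

**Proposition 4.1.** *Fix $A$ and $q$. Let $\Phi_{L,g}$ be a measurable family of $[0,1]$-valued functions of a finite subset of $[-A,A]^2$. Suppose each depends only on the relative order of the coordinates of the points and of at most $q$ vertical and horizontal lines. The lines may depend on $L$ and $g$. Then, in probability,*
$$\int_{\mathrm{UT}(X)}\big(\Phi_{L,g}(\Pi_g)-\mathbb E\,\Phi_{L,g}(\Pi)\big)\,dg\longrightarrow0 .$$
*Moreover, $\gamma$ typically equidistributes and fills.*

*Proof.* First replace $\gamma$ by the orbit segment of length $L$ of a Liouville-random vector. The points of $\Pi_g\cap[-A,A]^2$ are its visits to a transverse square $D_g$ of size $O(\varrho)$. Consider two squares $D_g$ and $D_{g'}$. Call the segment *bad* if two visits to their union are less than $\log^2L$ apart.

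By the closing lemma, a vector returning within $C\varrho$ of itself at a time in $[j,j+1]$ lies in a tube of measure $O(j\varrho^2e^{-j})$ about a closed geodesic. There are $O(e^j/j)$ such geodesics. So the probability of being bad, averaged over $(g,g')$, is $O(\varrho^2\log^2L)$. Outside a set of pairs of measure $o(1)$ it is at most $L^{-1/2}$.

Let $\phi_1,\dots,\phi_r$ be smooth functions on the two rescaled squares. Sum $\prod\phi_i$ over the $r$-tuples of visits that are pairwise $\log^2L$ apart. Thickening the squares along the flow expresses this sum through functions whose $C^d$ norms are polynomial in $L$. By multiple mixing its expectation is $\prod\int\phi_i+o(1)$.

In particular, the largest $\log^2L$-separated set of visits has bounded moments. The total number of visits therefore has moments bounded by powers of $\log L$. By Cauchy–Schwarz, bad segments contribute $o(1)$ to the sum above.

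So, after discarding bad segments, the factorial moments converge to those of two independent Poisson processes. Hence $(\Pi_g,\Pi_{g'})$ converges to such a pair, uniformly outside a set of $(g,g')$ of measure $o(1)$. Poisson points avoid given lines and have distinct coordinates. Thus the integral in the statement has mean and variance tending to zero.

We pass to closed geodesics by shadowing, as in [Bo] and [CKMV, §4]. The vectors that follow $\gamma$ closely for a full period form a set of measure at least $cLe^{-L}$. These sets have bounded overlap, and there are $\asymp e^L/L$ of them.

Such a segment is within $L^{-2}$ of $\gamma$ except during a time $O(\log L)$. So the segment and $\gamma$ give the same value of $\Phi_{L,g}$ for all but $o(1)$ of the $g$, apart from near-ties of coordinates, which are rare. An exceptional set of segments of measure $o(1)$ therefore gives an exceptional proportion $o(1)$ of closed geodesics.

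The same transfer, applied to the ergodic theorem, gives equidistribution. Equidistributing geodesics eventually fill [CKMV, §4]. ∎

## 5. The drilled model

**Proposition 5.1.** *Let $\varepsilon>0$ be small, and let $k$ be large in terms of $\varepsilon$ and $X$. Typically $M_\gamma$ is a Dehn filling of a hyperbolic manifold $M'$ glued along geodesic pants from:*

- *$(1+O(\varepsilon))\dfrac{L}{k!\,k\log k}$ copies of $N(\pi)$, for each indecomposable $\pi\in S_k$;*
- *other pieces of total volume $O(\varepsilon L)$.*

*The implied constants depend only on $X$.*

*Proof.* Choose a Birkhoff section $S$ [Fr]. Its return map $\varphi$ is pseudo-Anosov and has a Markov partition [FLP]. Typically $\gamma$ avoids the binding and the boundaries of the rectangles. Then $M_\gamma$ is a Dehn filling of the mapping torus of $\varphi$ on $S\setminus\gamma$. We construct a path to which Lemma 2.1 applies.

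**A section with long return time.** Define $T$ by $\log k=(1+2\varepsilon)T$. A *cylinder* is a vertical strip of a Markov rectangle, given by prescribing a finite future itinerary. There is a finite union $\Sigma$ of cylinders of equal length such that:

- every orbit meets $\Sigma$ within time $CT$;
- the return time lies in $[(1-\varepsilon)T,(1+\varepsilon)T]$ outside a subset of relative measure $\varepsilon$.

To find it, take a Rokhlin tower whose height corresponds to time $T$. Approximate its base by cylinders, after shifting it so that it depends only on the future. Add the very small set of cylinders that do not enter the base within one tower height. The second property follows from the ergodic theorem.

The geodesic meets $\Sigma$ in $n=(1+O(\varepsilon))L/T$ punctures.

Cut $\Sigma$ into finitely many vertical strips $U$ according to the itinerary until the next return. Each $U$ returns as a horizontal strip of a cylinder. There are at most $e^{CT}$ horizontal strips in each cylinder. A strip with return time $t$ has relative height $\asymp e^{-t}$. Call it *good* if $|t-T|\le\varepsilon T$ somewhere on it. The other strips contain $O(\varepsilon n)$ punctures.

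The iterates $\varphi^j(U)$ before return tile $S$. Let $\mathcal Q$ consist of curves surrounding these tiles, the $x$-comb in each tile, and a fixed pants decomposition of the rest. Outside the tiles, the moves needed to pass from $\varphi(\mathcal Q)$ to $\mathcal Q$ are bounded in number independently of $\gamma$.

It remains to work in each cylinder of $\Sigma$. We must pass from the horizontal strips, with their $x$-combs, to the vertical strips $U$.

**Slabs.** Cut each cylinder into vertical slabs of transverse measure $(1+\varepsilon)k\varrho^2$, with one smaller remainder. Suppose a slab has at least $k$ punctures and the leftmost $k$ have an indecomposable pattern. Then cut these off as a *regular* slab. Call all remaining slabs *irregular*.

After flowing for time $\log(1/\varrho)$, each original slab is a rectangle of bounded size in the rescaled chart at any of its points. So Proposition 4.1 applies. Each indecomposable pattern occurs in $(1+O(\varepsilon))n/(k\,k!)$ regular slabs. By subtraction, the irregular slabs contain $O(\varepsilon n)$ punctures.

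A *cell* is the intersection of a slab with a horizontal strip. A cylinder has at most $Ce^{(1+\varepsilon)T}\le\varepsilon k$ good strips. So there are $O(\varepsilon n)$ nonempty cells.

**The path.**

1. Rebracket each horizontal strip so that its cells are surrounded. This takes $O(n)$ moves.
2. Treat the nonempty cells as punctures, ordered by slab and then by height, and merge the strips by Lemma 2.2(2). Rebracket so that each slab is surrounded. This takes $O(\varepsilon nT)$ moves.
3. In each irregular slab, merge the cells to reach the $x$-comb. This takes $O(\varepsilon nT)$ moves in total.
4. In each cell of a regular slab, change the $x$-comb to the $y$-comb. A cell with $j$ punctures takes $O(j\log j)$ moves. For a puncture in a good strip, the Poisson mean of $\log j$ is at most $\log(1+Cke^{-(1-\varepsilon)T})=O(\varepsilon T)$. For the other $O(\varepsilon n)$ punctures it is at most $\log k$. By Proposition 4.1 the total is $O(\varepsilon nT)$.
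5. In each regular slab, rebracket to the $y$-comb and perform one comb step.
6. Rebracket along the strips $U$.

The rebracketings in steps 5 and 6 take $O(n)$ moves. So there are $O(\varepsilon L)$ moves in all, and Lemma 2.1 finishes the proof. ∎

## 6. Lower bound on the volume

### 6.1. Boxes and walls

Fix $k$ and parameters $K>0$, $m\in\mathbb N$ and $\Lambda\ge10$. The *box* at $g$ is the square $R=[0,\sqrt K]^2$ in the rescaled chart, with an $m\times m$ grid. In any chart we write $W,H$ for its width and height, and $w=W/m$, $h=H/m$. We ignore null sets of $g$ throughout.

On each of the left and right of $R$ there are four *zones*, at horizontal distances $[j\Lambda W,(j+1)\Lambda W]$ for $0\le j\le3$. A horizontal grid line is *blocked* if each zone contains a puncture less than $h/2$ above the line and a puncture less than $h/2$ below it. Vertical grid lines are treated symmetrically.

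A puncture of $R$ is *eligible* if it is alone in its grid row and grid column, neither of these is outermost, and the four grid lines bounding them are blocked. The box is *admissible* if:

- its four sides are blocked;
- it has at least $k$ eligible punctures;
- the set $P$ of the leftmost $k$ of these has an indecomposable pattern $\pi$.

The *lines* of an admissible box are its sides, the grid lines just left of and just below each point of $P$, and the grid lines just right of and just above the whole of $P$. All of them are blocked. They cut $R$ into $k$ inner columns, each containing one point of $P$, and two outer columns. The same holds for rows. The outer rows and columns form an annulus, the *frame*.

Let $Y$ be the universal cover of the punctured plane $\mathcal O$, with its set of cusps $\mathcal C$ added. The universal cover of $M_\gamma$ is $(Y\setminus\mathcal C)\times\mathbb R$. A *wall* is a lift to $Y$ of a leaf containing no puncture. Each wall separates $Y$. Distances between walls are measured in $\mathcal O$.

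Let $B$ be a lift of $R$. The *walls of $B$* are the lifts of its lines that meet $B$. *Beyond* a wall means on the side away from $B$. The vertical walls of $B$ cut $Y$ into *column cells*, and its horizontal walls cut $Y$ into *row cells*. We use two elementary facts.

**(W1)** If two vertical walls both cross two horizontal walls, the rectangle they bound in $\mathcal O$ contains no puncture. Indeed, its boundary lifts to a loop.

**(W2)** A lift of another rectangle either meets $B$, in a connected set, or lies beyond a single side wall of $B$. Indeed, a lift that misses $B$ and lies beyond no single side wall would cross two side walls that meet at a corner of $B$. It would then contain that corner.

### 6.2. The cocycle of a box

Let $\Gamma_B$ be the stabiliser of $B$. Filling the punctures outside $P$ maps $\Gamma_B$ onto $\pi_1\hat N$. So each lifted inner row or column of $B$ has a *value* in $\partial\mathbb H^3$, namely the parabolic point of its puncture in $P$. Each lifted frame has as value the parabolic point of the outer boundary, and outer rows and columns take the value of their frame.

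Define the value $\xi_B(a)$ of a point $a\in Y$ as follows.

- If $a$ is not beyond a vertical side wall, use the value of its column.
- If $a$ is beyond a vertical side wall and its row cell is an inner row, use the value of that row.
- Otherwise, use the value of the frame along that side wall.

This map is equivariant, depends only on the two cells containing $a$, and has the following property.

**(V)** For points beyond vertical side walls, the value depends only on the row cell. For points beyond horizontal side walls, it depends only on the column cell.

By (W1), blocking has two consequences. The same statements hold with the directions exchanged.

**(B1)** Suppose a horizontal wall of $B$ and another horizontal wall both cross two vertical walls that have a whole zone between them. Then the two horizontal walls are less than $h/2$ apart.

**(B2)** A vertical wall $\nu$ at distance more than $\Lambda W$ from $R$ crosses at most one horizontal wall of $B$. Hence the points beyond $\nu$ have at most two values. If they have two, then $\nu$ lies beyond a vertical side wall and the values are those of the two row cells it meets.

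For a set $E\subset\hat N$, let $\omega_B(a,b,c,d)$ be the signed volume of the part of the ideal tetrahedron $\xi_B(a),\dots,\xi_B(d)$ that lies over $N(\pi)\setminus E$. This is a $\Gamma_B$-invariant cocycle on $\mathcal C$ of norm at most $v_3$. It vanishes unless the four values are distinct.

**Lemma 6.1.** *Suppose $\gamma$ is sufficiently dense. One can choose $E$, depending only on $\pi$ and of volume at most $C_0k$ with $C_0$ absolute, so that the following holds. The sum of $\omega_B$ over the $\Gamma_B$-orbits of simplices of a lifted fundamental cycle is $\pm\mathrm{Vol}(N(\pi)\setminus E)$.*

*Proof.* The points beyond a side wall have $k+1$ values. Their convex hull, a *side hull*, has volume at most $2kv_3$. There are four side hulls up to $\Gamma_B$.

Along the two vertical sides, take the ideal triangles spanned by the frame value and two consecutive row values. They form a pleated punctured sphere $\tau_y$ in $\hat N$. Both $\tau_y$ and the bottom of $N(\pi)$ are cut into two halves by the broken line through $P$ in $y$-order. After adding $O(k)$ triangles along that line, corresponding halves have the same boundary. By coning, the two surfaces cobound $O(k)$ ideal tetrahedra. Define $\tau_x$ in the same way for the top of $N(\pi)$. Let $E$ be the union of the side hulls and all these tetrahedra.

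Triangulate $\mathrm{UT}(X)$ finely, with $\gamma$ as a full subcomplex. Join each vertex off $\gamma$ to $\gamma$ by a short path. Lifting assigns a cusp to every vertex and gives a fundamental cycle. Represent the values equivariantly by null vectors and extend linearly over simplices. This gives an equivariant map $f$ from $(Y\setminus\mathcal C)\times\mathbb R$ to $\overline{\mathbb H}{}^3$. We must show that the induced map to $\hat N$ has degree $\pm1$, with a constant sign, at almost every $x\in N(\pi)\setminus E$.

We compare $f$ with a model. Let $f_{\rm col}$ be $\xi_B$, made continuous by linear interpolation in thin strips along the walls. Define $f_{\rm row}$ in the same way with rows and columns exchanged. Place the strips for the side walls inside the frame, so that the two maps agree outside $B$.

Let $f_0$ equal $f_{\rm row}$ for $t\le0$ and $f_{\rm col}$ for $t\ge1$, and interpolate linearly in between. On $B/\Gamma_B$, the maps $f_{\rm col}$ and $f_{\rm row}$ give the homologous cycles $\pm\tau_y$ and $\pm\tau_x$, plus one-dimensional sets. So $f_0$ has the required degree.

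We claim that, on all but finitely many $\Gamma_B$-orbits of simplices, $f$ and $f_0$ take values in a common side hull or a common geodesic between two values. Each simplex, with its short paths, lies over a rectangle $Q\subset\mathcal O$, the shadow of a small flow box. There are four cases.

- If $Q$ misses $R$, the simplex lies beyond one side wall, by (W2).
- If $Q$ meets $R$ far in the future, it is very narrow. The simplex then stays in two adjacent column cells, or in an outer column cell and beyond the adjacent side.
- If $Q$ meets $R$ far in the past, it is very flat. The values are then those of two adjacent rows, or of one row and one puncture of $R$, or they lie in one horizontal side hull.
- Finitely many simplices over $\mathcal O$ remain. All but finitely many $\Gamma_B$-orbits of their lifts lie beyond one side wall.

This proves the claim. Near a cusp of an exceptional simplex, $f$ tends to the value of the cusp. There $f_0$ stays in a side hull containing that value, or on a geodesic ending at it. So the linear homotopy from $f$ to $f_0$ is proper over almost every $x\notin E$, and the degrees agree. ∎

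We choose the sign of $\omega_B$ so that the sum is nonnegative.

### 6.3. Counting the active boxes

Fix four cusps $a,b,c,d$. Call $B$ *active* if they have four distinct values. We measure sets of boxes by the Liouville measure of $g$ in the universal cover, divided by the transverse measure $(1+o(1))K\varrho^2$ of a box.

**Proposition 6.2.** *Each box has at most one active lift. For $L$ large, the boxes with an active lift have measure at most $\log m+C$, where $C$ depends only on $\Lambda$.*

*Proof.* Let $B\ne B'$ be lifts of the same box. No wall of $B$ meets a wall of $B'$, since a crossing would lie in both lifts. So each cusp either shares both its $B$-cells with $B'$, or shares both its $B'$-cells with $B$. If both lifts were active, there could be at most one cusp of each kind. This proves the first statement.

**Step 1: thin families.** Let $R^+$ be $R$ enlarged by $5\Lambda W$ horizontally and $5\Lambda H$ vertically. If the rectangles $R^+$ of a family meet pairwise, they have a common point $z$, by Helly's theorem for intervals.

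Use a chart centred at $z$. Each box then has a *phase* $t$, its position along the flow line $z$, with $W\sim\sqrt Ke^{-t}$ and $H\sim\sqrt Ke^t$. Its own chart is affine in this one, up to distortion $1+o(1)$. Per unit of phase, the family has measure at most $C$, and the boxes containing $z$ have measure $1$.

Call such a family *thin* if one of the following holds for all its members $B_1$, with a leaf depending on $B_1$.

- (i) Every member with $W\le W_1/20$ has a horizontal grid line within $Ch_1$ of the leaf.
- (ii) Every member with $W\ge W_1$ has a vertical side within $CW_1$ of the leaf.
- (iii) Every member with $W\ge W_1$ has a vertical grid line within $Cw_1$ of the leaf.

In each case the measure per unit of phase decays geometrically away from $B_1$, in the stated direction. Letting $B_1$ approach the extreme phase shows that a thin family has measure at most $C$.

In Steps 2 and 3 we fix the roles of the four cusps, which leaves boundedly many families. We treat vertical walls; the horizontal case is symmetric.

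**Step 2: far boxes.** Call an active $B$ *far* if some wall $\nu$ at distance more than $4\Lambda W$ has exactly two cusps, say $a$ and $b$, beyond it. By (B2), a wall $\lambda$ of $B$ crosses $\nu$ and separates $a$ from $b$. Choose a vertical wall $u$ crossing $\lambda$ in the second zone, between $B$ and $\nu$. By (B2) it separates $a,b$ from $c,d$.

Let $B_0$ be another such box. The walls $u$ and $u_0$ are nested; say $u$ is nearer to $a,b$. Then $\lambda_0$ crosses $u$ and $\nu$, so it is within $h/2$ of $\lambda$.

We claim that $u_0$ is within $4\Lambda W$ of $R$. Otherwise it lies on the opposite side of $R$, with $c$ and $d$ beyond it. It meets the row cell containing $\lambda_0$, which is the cell of $a$ or of $b$. By (B2), one of $c,d$ lies in this cell. This contradicts (V).

So $R^+$ and $R_0^+$ meet. Now take two such boxes with $W\le W_1/20$. If $u_1$ is nearer to $a,b$, then $\lambda$ crosses $u_1$. If $u$ is nearer, then $\lambda_1$ crosses $u$, and by the claim $u$ is within $3\Lambda W_1$ of $R_1$. In both cases $\lambda$ and $\lambda_1$ cross $\nu_1$ and a wall within $3\Lambda W_1$ of $R_1$. By (B1), condition (i) holds.

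**Step 3: off-centre boxes.** From now on we consider active boxes that are not far in either direction. Their enlargements meet pairwise. Otherwise a wall distant from both would separate two of them. By (B2) it would have two cusps on each side, and the boxes would be far.

Suppose a vertical side wall $s$ of $B$ has at least two cusps beyond it.

*Two cusps beyond $s$.* As $B_1$ is not far, every vertical wall inducing this splitting lies within $4\Lambda W_1$ of $R_1$. So (ii) holds.

*Three cusps $a,b,c$ beyond $s$.* Their row cells meet $s$; say that of $c$ is in the middle. The sides $s$ of all such boxes are nested. The two walls bounding the middle cell along $s$ separate $a$ and $b$, respectively, from the other two cusps. So they cross every side that is nearer to $a,b,c$. On the nearest of finitely many sides, the resulting intervals overlap pairwise. Hence, for any finitely many of these boxes, one horizontal wall $\lambda_0$ crosses all their sides and lies in all their middle cells.

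The boxes that have all these sides within $4\Lambda W$ satisfy (ii). For any other box $B$, some side $s^\sharp$ is at distance more than $4\Lambda W$. By (B2) it cannot have $a,b,c$ beyond it, so $d$ lies beyond it. Since $c$ and $d$ have different values, a wall $\lambda$ of $B$ crosses $s^\sharp$ and separates $d$ from $\lambda_0$. Let $s'$ be the side wall of $B$ facing $s^\sharp$.

Take two such boxes with $W\le W_1/20$. Applying (B2) to their nested sides shows that $R$ is within $2\Lambda W_1$ of $R_1$. Both $\lambda$ and $\lambda_1$ separate $d$ from $\lambda_0$. So both cross $s_1^\sharp$. They also both cross $s_1'$ if $\lambda$ is nearer to $\lambda_0$, and both cross $s'$ otherwise. By (B1), condition (i) holds.

*Four cusps beyond $s$.* Say their row cells occur along $s$ in the order $a,b,c,d$. Every horizontal wall separating $a,b$ from $c,d$ lies between two walls of $B$ that cross $s$, so it crosses $s$. These walls fill an interval $I$ of heights, which contains a line of $B$. The boxes with $|I|\le2h$ satisfy (i). If $|I|>2h_1$, then (B1) forces every side $s$ to lie within $\Lambda W_1$ of $R_1$. So the remaining boxes satisfy (ii).

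**Step 4: centred boxes.** In the remaining active lifts, each side wall has at most one cusp beyond it. By (W2) any two of them meet; otherwise the half-spaces beyond two facing side walls would cover $Y$. So their rectangles have a common point $z$, and their measure is at most $1$ per unit of phase.

*For two such lifts $B$ and $B'$, some vertical wall of $B$ crosses a horizontal wall of $B'$.* Suppose not. Then $B'$ lies in one column cell of $B$, which is not beyond a side. This cell contains at most one cusp. Each other cusp is beyond a vertical wall of $B$. The half-space beyond that wall lies beyond a vertical side of $B'$, and in the row cell of $B'$ containing $B$. By (V), three cusps then have the same value for $B'$, a contradiction.

It suffices to bound the measure in an arbitrary bounded range of phases, and we may assume that this measure exceeds $1$. Choose $t_+$ so that the centred boxes of phase at least $t_+$ have measure $1$. Let $h_+$ be the grid height at phase $t_+$. Among these boxes, those with a horizontal grid line within $\theta h_+$ of $z$ have measure at most $C\theta$. So, for a small fixed $\theta$, one of them, $B'$, has no such line.

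Consider the centred boxes $B$ with $10\Lambda H\le\theta h_+$. These include all centred boxes of phase less than $t_+-\log m-C$, and they satisfy $w\ge W'$. Each has a vertical wall $\lambda$ crossing a horizontal wall $\lambda'$ of $B'$. The boxes for which $\lambda$ passes over $R'$ satisfy (iii).

For the others, let $s$ be the side wall by which $\lambda$ leaves $B$, and let $s'$ be the side wall by which $\lambda'$ leaves $B'$. The wall $s$ meets $B'$ and $\lambda$, so it crosses $s'$. By (W1), the rectangle bounded by $s',\lambda,s,\lambda'$ has no puncture. Sort these boxes by the quadrant in which this rectangle lies.

Fix a member $B_1$, and use the two punctures that block $\lambda_1$ in the second zone. The one on the side of $R'$ shows that $\lambda_1$ is within $w_1/2$ of $R'$. The other would lie in the empty rectangle of any wider member $B$, unless its wall $\lambda$ is within $w_1$ of $R'$. So (iii) holds.

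Thus the centred boxes outside a range of phases of length $\log m+C$ have measure at most $C$. This completes the proof. ∎

### 6.4. The volume estimate

**Proposition 6.3.** *There is $c>0$ such that typically $\mathrm{Vol}(M_\gamma)\ge cL$. For every $\alpha<\limsup_k\alpha_k$, typically $\mathrm{Vol}(M_\gamma)\ge\alpha L$.*

*Proof.* Sum $\omega_B$ over the lifts of each admissible box, and integrate over $g$ with respect to Liouville measure. The result is a $\pi_1M_\gamma$-invariant cocycle $\Omega$. By Proposition 6.2,
$$\|\Omega\|_\infty\le(1+o(1))\,v_3K\varrho^2(\log m+C).$$
Unfolding the integral and using Lemma 6.1 gives
$$\Omega[M_\gamma]\ge\int_{\mathrm{UT}(X)}\mathbf 1_{\rm admissible}\,(V(\pi)-C_0k)_+\,dg .$$
Since $\varrho^2=\mathcal V/L$, inequality (2.1) and Proposition 4.1 give, in probability,
$$\frac{\mathrm{Vol}(M_\gamma)}L\ge\frac{\mathbb E\big[\mathbf 1_{\rm admissible}\,(V(\pi)-C_0k)_+\big]}{K(\log m+C)}-o(1). \tag{6.1}$$
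The expectation is for the Poisson process.

By Lemma 2.3 some pattern has $V(\pi)>C_0k$. It occurs in an admissible box with positive probability when $m\ge3k$. This proves the first claim.

For the second, fix $\eta>0$ and put $K=(1+\eta)k$ and $m=\lceil K/\delta\rceil$. For large $k$, the expected proportion of ineligible punctures is $O(\delta+e^{-\Lambda\delta/3})$. Choose $\delta$ small and then $\Lambda$ large, both independently of $k$. With probability at least $1-\eta$, the sides are then blocked and there are at least $k$ eligible punctures.

Condition on the punctures outside $R$ and on the two sets of coordinates of the punctures inside $R$. The matching between the two sets of coordinates is uniform. Eligibility is one condition on the abscissa and one on the ordinate. So, given the number of eligible punctures, the pattern of $P$ is uniform.

The main term in (6.1) is therefore at least
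$$\frac{(1-\eta)\,(\mathbb EV(\pi)-C_0k)}{(1+\eta)\,k\,(\log k+C_\eta)} .$$
Let $k\to\infty$ along a sequence realising the upper limit, and then let $\eta\to0$. ∎

## 7. Proof of the Main Theorem

**The constant.** By Proposition 5.1, for small $\varepsilon$ and large $k$ we typically have
$$\mathrm{Vol}(M_\gamma)\le\mathrm{Vol}(M')=(1+O(\varepsilon))\,\alpha_kL+O(\varepsilon L).$$
Together with Proposition 6.3, this shows that $\alpha_k$ converges to some $\kappa\in(0,\infty)$. It also shows that $\mathrm{Vol}(M_\gamma)/L\to\kappa$ in probability, and that typically
$$\mathrm{Vol}(M_\gamma)\ge(1-O(\varepsilon))\mathrm{Vol}(M').$$

**The limit.** The cores $N(\pi)$ make up a proportion $1-O(\varepsilon)$ of $M'$, and all indecomposable patterns occur with nearly equal frequency. Their boundaries are totally geodesic and have total area $O(L/\log k)$. So, for each $r$, the points within distance $r$ of these boundaries have volume $O_r(L/\log k)$. At any other point of a core, the ball of radius $r$ is the same in $M'$ as in $\hat N$. Hence $\mu_{M'}$ is as close to $\mu_k$ as we wish when $\varepsilon$ is small and $k$ is large.

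Now apply Proposition 2.4. For every $\eta>0$ and every sufficiently large $k$, typically
$$d(\mu_{M_\gamma},\mu_k)\le\eta .$$
Using the same $\gamma$ for two values of $k$ shows that $(\mu_k)$ is Cauchy. Let $\mu_\infty$ be its limit. Then $\mu_{M_\gamma}\to\mu_\infty$ in probability. Neither $\mu_k$ nor $\alpha_k$ involves $X$. A diagonal argument gives the set of density one.

**The limit is not $\mathbb H^3$.** Let $\mathcal P$ be the operator that averages over a unit ball in the universal cover. On $\mathbb H^3$ it has norm less than $1$. So the kernel of $\mathcal P^{2s}$ on $\mathbb H^3$ is bounded by $C\theta^{2s}$ for some $\theta<1$.

Choose $\eta$ with $1-\eta>\theta$, and fix $\varepsilon$ small and $k$ large. We use the natural map $F:M'\to M=M_\gamma$ of Appendix A. Strictly speaking it is defined on orbifold approximations of these manifolds, which may be taken to have the same limit.

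For each core $N_j\subset M'$, let $A_j$ be the set of points of $M$ whose only preimage lies in $N_j$. These sets are disjoint. Their volumes are bounded by a number $V_k$ independent of $\gamma$.

Most points of $M'$ are deep inside a core, and $F$ is nearly an isometry around most points. So the unit ball about a typical point of $A_j$ is covered by $F(N_j)$, and most points of this ball have a unique preimage. Therefore
$$\sum_j\langle\mathcal P\mathbf 1_{A_j},\mathbf 1_{A_j}\rangle\ge(1-\eta)\mathrm{Vol}(M).$$
By the spectral theorem and Jensen's inequality, the same sum with $\mathcal P^{2s}$ in place of $\mathcal P$ is at least $(1-\eta)^{2s}\mathrm{Vol}(M)$.

If $M_\gamma$ converged to $\mathbb H^3$, this second sum would be at most $(CV_k\theta^{2s}+o(1))\mathrm{Vol}(M)$. For large $s$ this is a contradiction. Theorem A is proved. ∎

## Appendix A. Stability of volume under Dehn filling

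We prove Proposition 2.4. Consider a sequence of fillings $M'\to M$ whose volume ratio tends to $1$. All errors $o(1)$ refer to this sequence.

**Reduction to the compact case.** Fill every cusp of $M'$ as an orbifold of large order. Use the given filling slope on the cusps that are filled in $M$. On the other cusps choose any slope, and fill $M$ in the same way. By Thurston's filling theorem [Th], the volumes and the measures $\mu_M,\mu_{M'}$ change as little as we like.

So we may assume that $M'$ and $M$ are quotients by cocompact lattices $\Gamma'$ and $\Gamma$. There is a surjection $\rho:\Gamma'\to\Gamma$ and a $\rho$-equivariant map $f:\mathbb H^3\to\mathbb H^3$ of degree one.

**The natural map.** Let $\nu_y$ be the visual measure from $y$, and choose $c>2$ with $c\to2$. Let $\sigma_x$ be the probability measure on $\mathbb H^3\times S^2$ proportional to
$$e^{-c\,d(x,y)}\,d\nu_{f(y)}(\zeta)\,dy .$$
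Let $F(x)$ be the barycentre of its $\zeta$-marginal. The map $F$ is $C^1$, equivariant and of degree one [BCG].

Let $\alpha$ be the unit vector at $x$ pointing to $y$, and let $\beta$ be the unit vector at $F(x)$ pointing to $\zeta$. Put $J=\int\beta\otimes\beta\,d\sigma_x$ and $A=\int\beta\otimes\alpha\,d\sigma_x$. By symmetry, $\int\alpha\otimes\alpha\,d\sigma_x=I/3$. Differentiating the barycentre equation gives $(I-J)\,dF=cA$. Hence
$$|\mathrm{Jac}\,F|\le\frac{c^3}{3^{3/2}}\,\frac{\sqrt{\det J}}{\det(I-J)}\le(c/2)^3 .$$
The second inequality is from [BCG, Appendix B], where it is also shown that near-equality forces $J$ to be near $I/3$.

We have $\int_{M'}\mathrm{Jac}\,F=\mathrm{Vol}(M)$. So $\mathrm{Jac}\,F\to1$ in $L^1$ for normalised volume. Since $F$ is onto, the area formula has two consequences. First, $F$ carries normalised volume to within $o(1)$ of normalised volume. Second, outside a set of relative volume $o(1)$, the point $x$ is the only preimage of $F(x)$.

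**Near a good point $F$ is nearly an isometry.** Suppose $\mathrm{Jac}\,F(x)\to1$. Then $J\to I/3$. By Cauchy–Schwarz, $3A$ has norm at most $1+o(1)$, and its determinant tends to $1$. So $3A$ is close to a rotation $O$, and $\int\langle\beta,O\alpha\rangle\,d\sigma_x\to1$.

Let $\iota$ be the isometry taking $x$ to $F(x)$ with derivative $O$. Then, with $\sigma_x$-probability tending to $1$, the point $\iota^{-1}\zeta$ is close to the direction of $y$ from $x$.

If $d(x,x')\le r$, then $\sigma_{x'}\le e^{cr}\sigma_x$. Also $d(x,y)\to\infty$ in probability, because $c\to2$. So the $\zeta$-marginal of $\sigma_{x'}$ is weakly close to $\iota_*\nu_{x'}$. By continuity of the barycentre, $\iota^{-1}F$ tends to the identity uniformly on every ball about $x$.

**The groups have the same limits.** Take such a point $x$ that is also the only preimage of its image, and for which $F(x)$ has trivial stabiliser. Conjugate so that $x$ is a fixed base point and $\iota$ is the identity.

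If $\gamma'\in\Gamma'$ stays bounded, equivariance gives $\rho(\gamma')\gamma'^{-1}\to1$. Conversely, let $\delta\in\Gamma$ stay bounded. Since $F$ is close to the identity on large balls, $F(x')=\delta F(x)$ for some $x'$ at bounded distance from $x$. By uniqueness of the preimage, $x'=\gamma'x$ for some $\gamma'\in\Gamma'$, and then $\rho(\gamma')=\delta$.

So $\Gamma'$ and $\Gamma$ have the same Chabauty limits. The isometries $\iota$ carry a uniformly random frame of $M'$ to a nearly uniform frame of $M$. Hence $d(\mu_M,\mu_{M'})\to0$. ∎
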